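\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{setting}[theorem]{Setting}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
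\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\dbar}{\overline{\partial}}
\DeclareMathOperator{\Ex}{Ex}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Supp}{Supp}

\title{Global deformations of Calabi--Yau 3-folds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a compact complex 3-fold which is deformation equivalent to a Ricci-flat K\"ahler manifold is itself K\"ahler. In particular, smooth limits of simply connected projective Calabi--Yau 3-folds are projective. This answers the Ricci-flat case of a question of Yau in dimension 3. The statement is false in every higher dimension.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

By a theorem of Kodaira and Spencer (\cite{KS60}), small deformations of a compact K\"ahler manifold are K\"ahler. Limits behave differently: Hironaka constructed a smooth family of 3-folds over a disc in which the central fibre is not K\"ahler, although all the others are projective (\cite{Hir62}). One may hope that a curvature condition rules this out. Yau asked whether a compact complex manifold is K\"ahler as soon as it can be deformed to a K\"ahler--Einstein manifold of non-positive scalar curvature (\cite[Chapter IX, Problem 55]{SY94}).

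For surfaces the answer is positive, because being K\"ahler only depends on the parity of $b_1$; the last case, that of K3 surfaces, is due to Siu (\cite{Siu83}). For negative curvature, Li recently proved that smooth limits of canonically polarised 3-folds are projective, and gave counterexamples in every dimension at least 4 (\cite{Li26}). In the Ricci-flat case, the answer is positive for complex tori by work of Catanese (\cite{Cat04}). It is negative from dimension 4 on, as a Mukai flop can destroy the K\"ahler property without changing the deformation type (\cite{Huy97, Nam01, Yos01}).

This article treats the remaining case of Ricci-flat 3-folds.

\begin{theorem}\label{t-main}
Let $\cX \to T$ be a smooth proper morphism onto a connected complex space, with connected fibres of dimension 3. If one fibre is K\"ahler with vanishing real first Chern class, then every fibre is K\"ahler.
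\end{theorem}

The main case is the following.

\begin{theorem}\label{t-cy}
Let $\cX \to \Delta$ be a smooth proper family of 3-folds over a disc. If one fibre is a simply connected projective manifold with trivial canonical bundle, then every fibre is projective.
\end{theorem}

Since K\"ahler Moishezon manifolds are projective, we obtain:

\begin{corollary}
A non-projective smooth Moishezon 3-fold with vanishing real first Chern class is not deformation equivalent to any K\"ahler manifold.
\end{corollary}

Two earlier lines of work bear on Theorem~\ref{t-cy}. The first concerns the statement that limits of projective manifolds are Moishezon; see Popovici \cite{Pop13, Pop19} and Barlet \cite{Bar17}. We do not rely on it: using Gauduchon metrics, as these authors do, we give a short proof of the case we need. The second is Wilson's study of the K\"ahler cone in families of \emph{projective} Calabi--Yau 3-folds (\cite{Wil92, Wil97}). He showed that the cone shrinks on special fibres containing certain surfaces ruled over an elliptic curve. Thus the limit of an ample class need not be nef, and it may have fixed divisors, even when the limit 3-fold is projective. This is the main difference with the canonically polarised case, where Li shows that the limit of the polarisation is semi-ample.

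We now describe the proof. Let $X$ be the central fibre and let $A$ be the limit of an ample class. After a sequence of analytic flops, $X$ becomes projective, and we can run an MMP for $A$ in the family. This shows that the divisors contracted by the ample model $X \dashrightarrow Y$ of $A$ are ruled over irrational curves. The heart of the argument is that $X \dashrightarrow Y$ is a morphism. To prove it, we return from a projective model to $X$ by flops which are directed by a divisor defined only \emph{near the flopped curves}. Since flops preserve singularities (\cite{Kol89}), this local divisor and $A$ must have the same sign on each curve that is flopped, and this forces all the flops to take place over $Y$. Finally, the morphism $X \to Y$ is locally projective, and we correct $A$ to a relatively ample class by local flops of the total space.

Section~\ref{s-prelim} contains the extension of the polarisation and the facts on flops that we use. Flops directed by local divisors are studied in Section~\ref{s-local}, and the MMP in the family in Section~\ref{s-mmp}. Theorems~\ref{t-cy} and~\ref{t-main} are proved in Section~\ref{s-proof}. Section~\ref{s-example} recalls why the dimension cannot be increased.

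\section{Preliminaries}\label{s-prelim}

\subsection{Notation}\label{ss-notation}

\begin{enumerate}
\item We work with complex analytic spaces, and we follow \cite{KM98} for the terminology of the MMP. We use the negativity lemma \cite[Lemma 3.39]{KM98} for projective morphisms of analytic spaces.

\item We denote by $\Delta$ a disc with coordinate $t$, which we shrink around $0$ when needed. A \emph{family} $\pi \colon \cX \to \Delta$ is a proper holomorphic submersion with connected fibres $X_t$. A property holds for \emph{general} $t$ if it holds outside a countable set.

\item A \emph{$K$-trivial 3-fold} is a normal compact Moishezon 3-fold $V$ with terminal singularities and $\omega_V \simeq \cO_V$. A bimeromorphic map between $K$-trivial 3-folds preserves discrepancies. Hence it is an isomorphism outside closed analytic subsets of dimension at most 1.

\item A \emph{contraction} is a proper bimeromorphic morphism $f \colon V \to \overline{V}$ of normal spaces. It is \emph{small} if its exceptional locus $\Ex(f) \subset V$ has codimension at least 2. A small contraction onto a manifold is an isomorphism. If $V$ has canonical singularities and trivial canonical sheaf, then so does $\overline{V}$, and $R^if_*\cO_V=0$ for $i>0$.

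\item Let $Z$ be a compact analytic subset of dimension at most 1 in a manifold. A \emph{transversal} to $Z$ is a small polydisc of codimension 1 that meets $Z$ transversally at one smooth point of a curve. It is a divisor on a small neighbourhood of $Z$, and it contains no compact curve.

\item\label{i-pic} Let $f \colon V \to \overline{V}$ be a contraction, where $V$ is smooth with trivial canonical bundle, and let $\Phi$ be a 1-dimensional fibre. The components of $\Phi$ are smooth rational curves. By the exponential sequence, a line bundle on the germ of $V$ along $\Phi$ is determined by its degrees on these components. If they are all non-negative, it is represented by sums of transversals through arbitrary general points, so it is generated by sections near $\Phi$.
\end{enumerate}

\subsection{Extending the polarisation}

\begin{lemma}\label{l-basic}
Let $\pi \colon \cX \to \Delta$ be a family.
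\begin{enumerate}
\item If one fibre is K\"ahler with trivial canonical bundle, then $\omega_{\cX} \simeq \cO_{\cX}$.
\item A line bundle $\cL$ that is ample on one fibre is ample on the general fibre. This holds over any connected Riemann surface.
\end{enumerate}
\end{lemma}

\begin{proof}
Hodge numbers are constant near a K\"ahler fibre. So in (1) the sheaf $\pi_*\omega_{\cX}$ is free of rank 1, and a generator has no zeros on the given fibre. Its zero divisor is then a sum of fibres, hence it is empty.

In (2), for $m \gg 0$ the sheaf $\cL^m$ is generated by $\pi_*\cL^m$ along the given fibre, and the induced map is finite there. The relative base locus has discrete image. Over the complement of this image, the same holds for the locus where the induced map is not finite.
\end{proof}

\begin{proposition}\label{p-extend}
Let $\pi \colon \cX \to \Delta$ be as in Theorem~\ref{t-cy}, and put $X=X_0$. After shrinking $\Delta$, there is a line bundle on $\cX$ which is ample on the general fibre. Moreover, $X$ is Moishezon and $H^1(X,\cO_X)=H^2(X,\cO_X)=0$.
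\end{proposition}

\begin{proof}
Let $c \in H^2(\cX,\bZ)$ restrict to an ample class on the given fibre. On that fibre $H^1(\cO)=0$, and so $H^2(\cO)=0$ by Serre duality. Thus $R^2\pi_*\cO_{\cX}$ is supported on a discrete set $\Sigma$. Over $\Delta \setminus \Sigma$ the class $c$ comes from a line bundle, so $c|_{X_t}$ is ample for general $t$ by Lemma~\ref{l-basic}. We shrink $\Delta$ so that $\Sigma \subset \{0\}$.

Represent $c$ by a closed real 2-form $\eta$. The class $[\eta^{0,2}] \in H^2(\cX,\cO_{\cX})$ is killed by some power $t^k$, and we take $k \geq 0$ minimal. Assume by contradiction that $k \geq 1$. Write $t^k\eta^{0,2}=\dbar v$ for a smooth $(0,1)$-form $v$ on $\cX$, and set $v_t=v|_{X_t}$. The form $v_0$ is $\dbar$-closed. The connecting homomorphism of
\[
0 \to \cO_{\cX} \xrightarrow{\ t\ } \cO_{\cX} \to \cO_X \to 0
\]
sends its class to $t^{k-1}[\eta^{0,2}] \neq 0$. It is therefore enough to show that $v_0$ is $\dbar$-exact.

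Let $\Gamma_0$ be a strictly positive $\partial\dbar$-closed $(2,2)$-form on $X$. It is the square of a Hermitian form (\cite{Mic82}), which we extend smoothly to the nearby fibres. By \cite{Gau77}, each of these metrics has a conformal multiple whose square $\Gamma_t$ is $\partial\dbar$-closed. The square of the conformal factor spans the 1-dimensional kernel of an elliptic operator depending smoothly on $t$. By \cite{KS60}, we can thus choose $\Gamma_t$ to depend smoothly on $t$.

For general $t$, the closed real form
\[
\eta|_{X_t}-d\bigl(t^{-k}v_t+\overline{t^{-k}v_t}\bigr)
\]
has type $(1,1)$ and is cohomologous to a K\"ahler form. By the $\partial\dbar$-lemma on $X_t$, its product with $\Gamma_t$ has positive integral. In other words,
\[
2\operatorname{Re}\bigl(t^{-k}g(t)\bigr) < \int_{X_t}\eta \wedge \Gamma_t, \qquad \text{where } g(t)=\int_{X_t}\partial v_t \wedge \Gamma_t.
\]
The right hand side of the inequality is bounded and $g$ is continuous. If $g(0) \neq 0$, the left hand side tends to $+\infty$ as $t \to 0$ in a suitable open sector. Hence $g(0)=0$.

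The forms $\Gamma_0$ span the space of $\partial\dbar$-closed $(2,2)$-forms. By the duality between Bott--Chern and Aeppli cohomology (\cite{Sch07}), we get $\partial v_0=\partial\dbar\varphi$ for some function $\varphi$. So $v_0-\dbar\varphi$ is $d$-closed. As $b_1(X)=0$, it is $d$-exact, and therefore $v_0$ is $\dbar$-exact.

This shows that $k=0$, so $c$ is the class of a line bundle on $\cX$. Its restriction to $X$ is big by upper semi-continuity, hence $X$ is Moishezon. Being simply connected, it has $H^1(X,\cO_X)=0$. We conclude by Lemma~\ref{l-basic} and Serre duality.
\end{proof}

\subsection{Flops and families}

We use the following standard dimension count; compare \cite{Kol91, Wil92, Li26}.

\begin{lemma}\label{l-curves}
Let $\cU \to \Delta$ be a submersion, where $\cU$ is a smooth 4-fold with trivial canonical bundle. A smooth rational curve $C \subset U_0$ either moves in $U_0$, or deforms to $U_t$ for all small $t$.
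\end{lemma}

\begin{proof}
The normal bundle of $C$ in $\cU$ has rank 3 and degree $-2$. So the Douady space of $\cU$ has dimension at least $\chi(N_{C/\cU})=1$ at $C$. Every compact curve lies in a fibre, and on a curve germ of the Douady space the function $t$ is either constant or open.
\end{proof}

The construction in the next lemma comes from \cite[\S 2]{Kol89}; see also \cite[Theorem 6.14]{KM98} and \cite[\S 11]{KM92}.

\begin{lemma}\label{l-flop}
Let $F \colon \cV \to \overline{\cV}$ be a small contraction with fibres of dimension at most 1. Let $D$ be a Cartier divisor, defined near $\Ex(F)$, such that $-D$ is $F$-ample. Assume that either
\begin{enumerate}
\item[(a)] $\cV$ is a $K$-trivial 3-fold; or
\item[(b)] $\cV$ is a smooth 4-fold with trivial canonical bundle and a submersion to $\Delta$, and $F$ is a morphism over $\Delta$.
\end{enumerate}
Then there is a small contraction $F^+ \colon \cV^+ \to \overline{\cV}$, the \emph{flop}, such that the strict transform $D^+$ is Cartier and $F^+$-ample. Every point of $\overline{\cV}$ has a neighbourhood whose preimages in $\cV$ and $\cV^+$ are isomorphic, over $\Delta$ in case (b).

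In case (b), suppose moreover that the sum $E$ of the prime divisors contracted by $F_0 \colon V_0 \to \overline{V}_0$ is non-zero and that $-E$ is $F_0$-ample. Then $V_0 \dashrightarrow V_0^+$ is an isomorphism, and there is an effective $F_0$-exceptional divisor $B \neq 0$ such that
\[
G|_{V_0}=G^+|_{V_0^+}+B
\]
for every divisor $G \sim D$ whose support does not contain $V_0$.
\end{lemma}

\begin{proof}
In case (a), $\overline{\cV}$ is Gorenstein and terminal, hence cDV. In case (b), $\overline{V}_0$ is normal because $R^1F_*\cO_{\cV}=0$. It has a crepant resolution with fibres of dimension at most 1, so it is cDV as well (\cite[\S 5.3]{KM98}). Thus, near a point over which $F$ is not an isomorphism, $\overline{\cV}$ has an equation $x^2=h(y,z,u)$, respectively $x^2=h(y,z,u,t)$. The involution $\iota \colon x \mapsto -x$ has smooth quotient, so it acts as $-1$ on the local class group. Hence $\iota \circ F$ has the required properties locally. These local flops glue, as they all coincide with the relative $\operatorname{Proj}$ of $\bigoplus_m F_*\cO(mD)$.

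For the last part, the local isomorphisms identify $E$ with the sum $E^+$ of the $F_0^+$-exceptional divisors. So $-E^+$ is $F_0^+$-ample. The crepant resolutions $V_0$ and $V_0^+$ are isomorphic in codimension 1 and $E^+$ is the strict transform of $E$, hence they are isomorphic. The difference $B=G|_{V_0}-G^+|_{V_0^+}$ is exceptional and independent of $G$. As $-B$ is $F_0$-ample, we conclude by the negativity lemma.
\end{proof}

Let $\cV \to \Delta$ be a family of 3-folds with trivial canonical bundle. A contraction $f \colon V_0 \to \overline{V}_0$ has $R^1f_*\cO_{V_0}=0$, so it extends to a contraction $F \colon \cV \to \overline{\cV}$ over $\Delta$ by \cite[Proposition 11.4]{KM92}. If $f$ is small, then so are all the $F_t$. By Lemma~\ref{l-flop}, a flop of $V_0$ therefore extends to a map of families $\cV \dashrightarrow \cV^+$ that is an isomorphism in codimension 1 on every fibre.

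\begin{setting}\label{set}
Let $\cX \to \Delta$ be as in Theorem~\ref{t-cy}, and put $X=X_0$. By Proposition~\ref{p-extend}, we can fix an effective divisor $\cA$ on $\cX$ that contains no fibre and is ample on the general fibre. We put $A=\cA|_X$.

A \emph{model} is a 3-fold $V$ obtained from $X$ by a finite sequence of flops. It is smooth, and it is the central fibre of a family $\cV$ obtained by extending these flops. We use the same letter for a divisor on $X$ and for its strict transform on a model. Since $H^2(V,\cO_V)=0$, line bundles on $V$ extend to any family with central fibre $V$.
\end{setting}

\section{Flops directed by a local divisor}\label{s-local}

In this section, $\phi \colon V \dashrightarrow V'$ is a bimeromorphic map of $K$-trivial 3-folds. We fix compact analytic subsets $Z$ and $Z'$ of dimension at most 1 such that $\phi$ induces an isomorphism $V \setminus Z \simeq V' \setminus Z'$. A neighbourhood $U$ of $Z$ determines a neighbourhood $U'=(U \setminus Z) \cup Z'$ of $Z'$, and a divisor $D$ on $U$ has a strict transform $D'$ on $U'$.

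\begin{lemma}\label{l-compare}
Suppose that $D$ and $D'$ are Cartier.
\begin{enumerate}
\item If $D$ has degree 0 on every curve in $Z$, then $D'$ has degree 0 on every curve in $Z'$.
\item If $D$ is positive on every curve in $Z$ and $D'$ is non-negative on every curve in $Z'$, then $\phi^{-1}$ is a morphism.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $p \colon W \to V$ and $q \colon W \to V'$ be a common resolution with $W$ projective. The divisor $R=q^*D'-p^*D$ on $p^{-1}(U)$ is exceptional for both $p$ and $q$. A curve contracted by $q$ is mapped by $p$ to a point or into $Z$, and symmetrically. In both cases the negativity lemma gives $R=0$. This proves (1). In (2), it follows that $p$ contracts every curve contracted by $q$, so $p$ factors through $q$.
\end{proof}

The following is a local form of an argument in \cite[\S 4]{Kol89}.

\begin{lemma}\label{l-directed}
Let $D_1$ and $D_2$ be effective Cartier divisors on $U'$ without common components, having the same degree on every curve in $Z'$. Then every irreducible curve $C \subset Z'$ with $D_1 \cdot C<0$ is the exceptional locus of a small contraction. After flopping $C$, the strict transforms of $D_1$ and $D_2$ satisfy the same assumptions. Every sequence of such flops is finite.
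\end{lemma}

\begin{proof}
The curve $C$ is a component of $D_1 \cap D_2$. Let $I$ be the corresponding primary component of the ideal of $D_1 \cap D_2$. Let $\mu$ be the normalised blow-up of $I$, and let $G$ be the Cartier divisor defined by $I$ on it. The divisors $\mu^*D_i-G$ are effective, and they have no common point over a general point of $C$. Since $-G$ is $\mu$-ample and $D_1 \cdot C=D_2 \cdot C$, it follows that $(\mu^*D_1-G)|_G$ is nef. On the other hand, $(-k\mu^*D_1-G)|_G$ is ample for $k \gg 0$. Hence $-G|_G$ is ample, and $G$ can be contracted to a point by Grauert's criterion (\cite[\S 3]{Gra62}). This contraction factors through $\mu$, so $C$ can be contracted.

The flop exists and keeps the $D_i$ Cartier by Lemma~\ref{l-flop}. Their degrees remain equal by Lemma~\ref{l-compare}(1).

Consider the divisorial valuations of discrepancy 1 with centre in $Z'$. There are finitely many of them: each is either the blow-up of a curve in $Z'$, or an exceptional divisor of a fixed resolution of the singular points. This set is not changed by the flops, and it contains the blow-up of $C$. The sum of the orders of $D_1$ along these valuations is a non-negative integer, and it drops at every flop by \cite[Lemma 3.38]{KM98}.
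\end{proof}

The next statement says that the wall defined by a flopping contraction on one 3-fold cannot pass through the local ample cone of another.

\begin{proposition}\label{p-wall}
Assume that $V$ and $V'$ are smooth, and let $D$ be a divisor on $U$ which is positive on every curve in $Z$. Let $g \colon V' \to \overline{V}$ be a small contraction with $\Ex(g) \subset Z'$. If $D'$ has degree 0 on every curve contracted by $g$, then $g$ is an isomorphism.
\end{proposition}

\begin{proof}
After shrinking $U$, choose two sums of transversals $D_1$ and $D_2$ with disjoint supports and the same degrees as $D$ on the curves in $Z$. By Lemma~\ref{l-compare}(1), their strict transforms have degree 0 on the curves contracted by $g$. By \S\ref{ss-notation}(\ref{i-pic}), their images on $\overline{V}$ are Cartier.

We apply Lemma~\ref{l-directed} to the $K$-trivial 3-fold $\overline{V}$ and the subset $g(Z')$. After finitely many flops we reach a 3-fold $V''$ on which $D_1$ is non-negative on all the curves in the corresponding subset. By Lemma~\ref{l-compare}(2), the map $V'' \dashrightarrow V$ is a small contraction. As $V$ is smooth, it is an isomorphism. Flops preserve the analytic singularities by Lemma~\ref{l-flop}, so $\overline{V}$ is smooth. Therefore $g$ is an isomorphism.
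\end{proof}

We now apply this to the general fibre of our family.

\begin{corollary}\label{c-sign}
In Setting~\ref{set}, let $V$ be a model and let $g \colon V \to \overline{V}$ be a small contraction which is not an isomorphism. Let $Z \subset X$ be a compact analytic subset of dimension at most 1, outside of which $g$ and all the flops from $X$ to $V$ are isomorphisms. Let $M$ be a sum of transversals to $Z$, possibly zero, and let $a$ be a positive integer. Then $aA+M$ has non-zero degree on some curve contracted by $g$.
\end{corollary}

\begin{proof}
Suppose not. We extend $g$ to $G \colon \cV \to \overline{\cV}$. We also extend $M$ to a sum of transversals $\cM$ on a neighbourhood $\cU$ of $Z$ in $\cX$. By \S\ref{ss-notation}(\ref{i-pic}), the strict transform of $a\cA+\cM$ is trivial near every positive-dimensional fibre of $g$. So, for small $t$, it has degree 0 on every curve contracted by $G_t$. The curves contracted by $g$ do not move in $V$, hence $G_t$ is not an isomorphism by Lemma~\ref{l-curves}.

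Choose a small $t$ such that $\cA|_{X_t}$ is ample. The flops from $X_t$ to $V_t$ and the contraction $G_t$ are isomorphisms outside a compact analytic subset $Z_t \subset \cU \cap X_t$ of dimension at most 1. Since $\cM$ is effective and contains no compact curve, $a\cA+\cM$ is positive on every curve in $Z_t$. This contradicts Proposition~\ref{p-wall}.
\end{proof}

\begin{corollary}\label{c-proj-model}
In Setting~\ref{set}, there exists a projective model.
\end{corollary}

\begin{proof}
Let $X^m$ be a projective $\bQ$-factorial minimal model of a projective resolution of $X$. By the negativity lemma it is crepant to $X$, so it is a $K$-trivial 3-fold. We apply Lemma~\ref{l-directed} to the strict transforms on $X$ of two general members of a very ample linear system on $X^m$. By Lemma~\ref{l-compare}(2), we reach a model $V$ with a small contraction $g \colon V \to X^m$. As $X^m$ is $\bQ$-factorial, $A$ has degree 0 on the curves contracted by $g$. By Corollary~\ref{c-sign} with $M=0$, the map $g$ is an isomorphism.
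\end{proof}

\section{Running an MMP for the limit polarisation}\label{s-mmp}

We work in Setting~\ref{set} throughout this section. Our goal is to describe the divisors contracted by the ample model of $A$.

\subsection{Divisorial contractions which become small}

We use the following theorem of Wilson (\cite{Wil92}, \cite[\S 3]{Wil97}): if the contraction of an extremal ray on a smooth projective Calabi--Yau 3-fold maps a divisor onto a curve, then this curve is smooth. The next lemma also belongs to Wilson's circle of results. We give a direct proof.

\begin{lemma}\label{l-genus}
Let $V$ be a projective model and let $\cV \to \Delta$ be any family with central fibre $V$. Let $f \colon V \to \overline{V}$ be the divisorial contraction of an extremal ray, with exceptional divisor $E$, and let $F$ be its extension to $\cV$. If $F_t$ is small for $t \neq 0$, then $\Gamma=f(E)$ is a smooth curve of positive genus.
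\end{lemma}

\begin{proof}
Since $-E$ is $f$-ample, $R^if_*\cO_V(-E)=0$ for $i>0$ by Kawamata--Viehweg vanishing. Hence $Rf_*\cO_E=\cO_\Gamma$, and $Rf_*\omega_E[2]=\omega_\Gamma^\bullet$ by duality. We compute the direct images of $\cO_V(E)$ from
\[
0 \to \cO_V \to \cO_V(E) \to \omega_E \to 0.
\]
Let $\cL$ be an extension of $\cO_V(E)$ to $\cV$. We have a long exact sequence
\[
\cdots \to R^{i-1}f_*\cO_V(E) \to R^iF_*\cL \xrightarrow{\ t\ } R^iF_*\cL \to R^if_*\cO_V(E) \to \cdots.
\]

Suppose that $\Gamma$ is a point. Then $R^1f_*\cO_V(E)=0$ and $R^2f_*\cO_V(E)=\bC$. So $R^2F_*\cL$ is non-zero and has no $t$-torsion. But it is supported on the central fibre, as $F_t$ is small for $t \neq 0$. This is a contradiction.

Thus $\Gamma$ is a curve, and it is smooth by Wilson's theorem. Now $f_*\cO_V(E)=\cO_{\overline{V}}$ and $R^1f_*\cO_V(E)=\omega_\Gamma$. Put $\cG=R^1F_*\cL$. Then $\cG/t\cG=\omega_\Gamma$, while the kernel $\cG[t]$ of $t$ on $\cG$ is a quotient of $\cO_{\overline{V}}$.

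Let $\cT \subset \cG$ be the subsheaf of $t$-power torsion. The sheaf $\cG/\cT$ is flat over $\Delta$ and has finite support on the general fibre. So its restriction to $\overline{V}$ has finite length $n \geq 0$. The sheaves $\cG[t]=\cT[t]$ and $\cT/t\cT$ have the same class in the Grothendieck group of $\overline{V}$. It follows that the Hilbert polynomial of $\cG[t]$ is that of $\omega_\Gamma$ minus $n$. In particular, $\cG[t]$ surjects onto $\cO_\Gamma$ with a kernel of finite length. We get
\[
\chi(\omega_\Gamma) \geq \chi(\cG[t]) \geq \chi(\cO_\Gamma),
\]
which means that $g(\Gamma) \geq 1$.
\end{proof}

\begin{definition}
A prime divisor $E$ on $X$ is \emph{irregular} if, on some model, it admits a surjective morphism onto a smooth curve $\Gamma$ of positive genus. Any resolution $\widehat{E}$ of $E$ then has a morphism to $\Gamma$. We call an irreducible curve on $\widehat{E}$ \emph{horizontal} if it dominates $\Gamma$.
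\end{definition}

\begin{remark}\label{r-horizontal}
On every model, the image of a horizontal curve is a curve of positive geometric genus. Indeed, this is clear on the model appearing in the definition. As flopping curves are rational, every flop is an isomorphism at the general point of such a curve.
\end{remark}

\begin{proposition}\label{p-fixed}
Let $\cL$ be a line bundle on $\cX$ which is ample on the general fibre. For $m$ sufficiently divisible, all the fixed components of $|\cL^m|_X|$ are irregular.
\end{proposition}

\begin{proof}
After replacing $\cL$ with a power, we may assume that $\cL=\cO_{\cX}(\mathcal{D})$ for an effective divisor $\mathcal{D}$ containing no fibre. By Corollary~\ref{c-proj-model}, we can start from a family $\cV$ whose central fibre $V$ is a projective model. We modify $\cV$ by flops. At each stage, the central fibre will be a projective model, and $V_t$ will be isomorphic to $X_t$ in codimension 1 for $t \neq 0$. We write $D$ for the restriction to the central fibre of the strict transform of $\mathcal{D}$. It is an effective divisor.

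Suppose that $D$ is not nef. The cone theorem for $(V,\varepsilon D)$ gives a birational contraction $f$ of a $D$-negative extremal ray. Let $F$ be its extension to $\cV$, so that $-\mathcal{D}$ is $F$-ample. For general $t$, the stable base locus of $\mathcal{D}|_{V_t}$ has dimension at most 1, and it contains $\Ex(F_t)$. Hence, after shrinking $\Delta$, the map $F_t$ is small for all $t \neq 0$. By Lemma~\ref{l-genus}, either $f$ is small, or it contracts an irregular divisor $E$ onto a curve. In both cases $F$ is small with fibres of dimension at most 1, and we replace $\cV$ with its flop.

By Lemma~\ref{l-flop}, the effect on the central fibre is as follows. If $f$ is small, then $V$ undergoes a $D$-flop and $D$ is replaced by its strict transform. Otherwise $V$ does not change, and $D$ is replaced by $D-bE$ for an integer $b>0$. As $D$ stays effective, the second case occurs finitely many times. Sequences of $D$-flops of smooth projective 3-folds terminate (\cite[Corollary 6.19]{KM98}). So the process stops.

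At the end, $D$ is nef. It is big by upper semi-continuity, hence semi-ample by the base-point free theorem. Its strict transform on $X$ is $\mathcal{D}|_X-B$, where $B$ is an effective divisor with irregular components. So the fixed part of $|m\mathcal{D}|_X|$ is at most $mB$ for $m$ sufficiently divisible.
\end{proof}

\subsection{The ample model}

The section ring of $A$ can be computed on a projective model, where a small multiple of $A$ is a klt adjoint divisor. So it is finitely generated (\cite{BCHM10}), and there is an effective $\bQ$-divisor $N$ such that the fixed part of $|mA|$ is $mN$ for all sufficiently divisible $m$. We write
\[
A=P+N.
\]
As $|mP|$ has no fixed components, a $P$-MMP on a projective model consists of flops. It ends with a projective model $X'$ on which $P$ is semi-ample and big. Let $f' \colon X' \to Y$ be the induced contraction. Then $Y$ is projective and $P$ is the pull-back of an ample $\bQ$-divisor on $Y$. Since $h^0(mP+mN)=h^0(mP)$, the divisor $N$ is $f'$-exceptional.

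\begin{proposition}\label{p-ample-model}
Let $V$ be a model such that the induced map $f \colon V \dashrightarrow Y$ is a morphism. Then:
\begin{enumerate}
\item every $f$-exceptional prime divisor is irregular;
\item every rational curve contained in an $f$-exceptional divisor is contracted by $f$; and
\item the fibres of $f$ have dimension at most 1.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $E$ be an $f$-exceptional prime divisor. For $k \gg 0$, the divisor $kA+E$ extends to a line bundle on $\cX$ which is ample on one fibre, hence on the general fibre. As $kA+E=kP+(kN+E)$ and $kN+E$ is effective and exceptional, $E$ is a fixed component of all sufficiently divisible multiples. So (1) follows from Proposition~\ref{p-fixed}.

For (2), we may assume that $f(E)$ is a curve. Let $\widehat{E} \to E$ be a resolution. The general fibres of $\widehat{E} \to f(E)$ are unions of rational curves, so they are contracted by $\widehat{E} \to \Gamma$. Thus the two maps have the same Stein factorisation. A curve in $\widehat{E}$ which maps onto a rational curve $C \subset E$ is not horizontal by Remark~\ref{r-horizontal}. Hence $f(C)$ is a point.

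For (3), we have to show that no divisor is contracted to a point, so we may assume that $V=X'$. Suppose that a fibre $\Phi$ has dimension 2. Its 2-dimensional components are irregular by (1). Let $R \subset \Phi$ be a point or a rational curve. For each 2-dimensional component $E$ of $\Phi$, the preimage of $R$ in $\widehat{E}$ contains no horizontal curve by Remark~\ref{r-horizontal}. So it lies in finitely many fibres of $\widehat{E} \to \Gamma$. Every rational curve in $E$ that meets $R$ is the image of a component of one of these fibres. Hence $R$ meets only finitely many rational curves of $\Phi$.

It follows that the points joined to a given point by chains of rational curves in $\Phi$ lie on countably many curves. But $Y$ has canonical singularities, so $\Phi$ is rationally chain connected by \cite[Corollary 1.5]{HM07}. This is a contradiction.
\end{proof}

\section{Deformations of Ricci-flat 3-folds}\label{s-proof}

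\subsection{Deformations of simply connected Calabi--Yau 3-folds}

We keep Setting~\ref{set} and the notation of the previous section.

\begin{proposition}\label{p-morphism}
The map $X \dashrightarrow Y$ is a morphism.
\end{proposition}

\begin{proof}
Let $Z \subset X$ be a compact analytic subset of dimension at most 1, outside of which all the flops from $X$ to $X'$ are isomorphisms. Choose two sums of transversals $D_1$ and $D_2$, with disjoint supports and of degree 1 on each curve in $Z$. By Lemma~\ref{l-compare}(1), their strict transforms on $X'$ satisfy the assumptions of Lemma~\ref{l-directed}. So we can flop $D_1$-negative curves, starting from $X'$, until none is left. By Lemma~\ref{l-compare}(2), the final model has a small contraction onto $X$, hence it is $X$.

It remains to see that each of these flops takes place over $Y$. Let $V$ be a model in the sequence, assume that $f \colon V \to Y$ is a morphism, and let $C$ be the curve to be flopped. It is a rational curve with $D_1 \cdot C<0$. If $A \cdot C \geq 0$, the divisor
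\[
(-D_1 \cdot C)\,A+(A \cdot C)\,D_1
\]
has degree 0 on $C$, which contradicts Corollary~\ref{c-sign}. Thus $A \cdot C<0$. As $P$ is nef on $V$, we get $N \cdot C<0$, so $C \subset \Supp(N)$. By Proposition~\ref{p-ample-model}(2), $f$ contracts $C$. Therefore the next model has a morphism to $Y$ as well.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t-cy}]
As any point of the disc can be taken as its centre, it is enough to show that $X$ is projective. By Propositions~\ref{p-morphism} and~\ref{p-ample-model}, we have a contraction $f \colon X \to Y$ with fibres of dimension at most 1. Since $Y$ is projective, we only need an $f$-ample divisor.

Let $F \colon \cX \to \cY$ be the extension of $f$. Let $\mathcal{S}$ be the image of the restriction map $F_*\cO_{\cX}(\cA) \to f_*\cO_X(A)$, and let $B$ be the divisorial part of the base scheme of $f^*\mathcal{S} \to \cO_X(A)$. We put $Q=A-B$, and we claim:
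\begin{itemize}
\item[$(*)$] $Q$ is $f$-nef, and it is positive on every contracted irreducible curve that does not move in $X$.
\end{itemize}

Fix $y \in Y$ with $\dim f^{-1}(y)=1$. Let $\cW$ be a small neighbourhood of $y$ in $\cY$, which we shrink when needed, and put $\cU=F^{-1}(\cW)$. Suppose that $\cA \cdot C<0$ for some component $C$ of $f^{-1}(y)$. By \S\ref{ss-notation}(\ref{i-pic}), a sum of transversals to the other components defines a contraction $G$ of $\cU$ over $\cW$, whose only positive-dimensional fibre over $y$ is $C$. Then $-\cA$ is $G$-ample. As $\cA$ is ample on the general fibre, $\Ex(G) \subset U_0$. In particular, $G$ is small, and $G_0$ contracts a divisor by Lemma~\ref{l-curves}. The sum $E$ of the $G_0$-exceptional divisors is not $G_0$-nef by the negativity lemma. Hence $E \cdot C<0$, and $-E$ is $G_0$-ample.

We now replace $\cU$ with its flop. The fibres over $t \neq 0$ do not change. By Lemma~\ref{l-flop}, the central fibre does not change either, while the effective divisor $\cA|_{U_0}$ strictly decreases. So, after finitely many such steps, we reach $\cU^+ \to \cW$ with central fibre $U_0$, on which the strict transform $\cA^+$ is non-negative on all the components of $f^{-1}(y)$.

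The sections of $\cA$ on $\cU$ are the same as the sections of $\cA^+$ on $\cU^+$. By Lemma~\ref{l-flop}, there is an effective divisor $B_y$ on $U_0$ such that the zero divisors of the two restrictions to $U_0$ differ by $B_y$, for every section not vanishing on $U_0$. As $\cA^+$ is generated by sections, again by \S\ref{ss-notation}(\ref{i-pic}), we get $B_y=B|_{U_0}$. Thus $Q|_{U_0}=\cA^+|_{U_0}$ is non-negative on the components of $f^{-1}(y)$. If a component $C$ does not move in $X$, then by Lemma~\ref{l-curves} it deforms in $\cU^+$ to curves $C_t \subset U_t^+=U_t \subset X_t$. Hence $Q \cdot C=\cA \cdot C_t>0$. This proves $(*)$.

Let $H$ be the strict transform on $X$ of a very ample divisor on a projective model. If an irreducible curve $C$ moves in $X$, a general deformation of it meets the open set on which $|H|$ is an embedding. So $H \cdot C>0$. By $(*)$, for every $y \in Y$ there is a rational number $\varepsilon_y>0$ such that $Q+\varepsilon_yH$ is ample on $f^{-1}(y)$. It is then ample over a neighbourhood of $y$. As $Q$ is $f$-nef, the same holds over that neighbourhood for every $0<\varepsilon \leq \varepsilon_y$. By compactness of $Y$, the divisor $Q+\varepsilon H$ is $f$-ample for $0<\varepsilon \ll 1$.
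\end{proof}

\subsection{The general case}

\begin{proof}[Proof of Theorem~\ref{t-main}]
Any two points of $T$ are joined by a chain of holomorphic discs, and the vanishing of the real first Chern class is a deformation invariant. So we may assume that $T=\Delta$, and it is enough to show that $X=X_0$ is K\"ahler.

A finite \'etale cover of a fibre extends to the family, and a compact manifold with a finite \'etale K\"ahler cover is K\"ahler. By the Beauville--Bogomolov decomposition (\cite{Bea83}), we may thus assume that the given fibre is a simply connected projective 3-fold with trivial canonical bundle, a torus, or the product of a K3 surface and an elliptic curve. The first case is Theorem~\ref{t-cy}. In the other two cases, we write $b_1=2q$, with $q=3$ and $q=1$ respectively. By Lemma~\ref{l-basic}, all the fibres have trivial canonical bundle.

The sheaf $\pi_*\Omega^1_{\cX/\Delta}$ is locally free of rank $q$, and its fibre at any $t$ is a subspace $H_t \subset H^0(X_t,\Omega^1_{X_t})$. Its sections are fibrewise closed near the given fibre, hence everywhere. The map $H_t \oplus \overline{H}_t \to H^1(X_t,\bC)$ is injective, as pluriharmonic functions on $X_t$ are constant. So it is bijective. The periods of $H_t$ therefore form a lattice, and integration defines a holomorphic map $a_t$ from $X_t$ to a $q$-dimensional torus, which is surjective on fundamental groups.

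Suppose that $q=3$; this case is due to Catanese (\cite{Cat04}). The cohomology ring of $X$ is the exterior algebra on $H^1(X,\bC)$. So the product of a basis of $H_0$ is a non-zero holomorphic 3-form, and it has no zeros. Thus $a_0$ is \'etale and $X$ is a torus.

Suppose that $q=1$. Locally on $\Delta$, after choosing a section, the maps $a_t$ form a proper holomorphic map from $\cX$ onto a family of elliptic curves. The smooth fibres of such a map are all diffeomorphic. So the smooth fibres of $a_0$ are simply connected, and they are K3 surfaces by adjunction.

Let $\alpha$ generate $H_0$. By upper semi-continuity, $X$ has a non-zero holomorphic 2-form $\sigma$. If $\alpha \wedge \sigma=0$, then over the regular values of $a_0$ we have $\sigma=\alpha \wedge \beta$ for a relative holomorphic 1-form $\beta$. As the fibres are K3 surfaces, this gives $\sigma=0$, which is absurd. So $\alpha \wedge \sigma$ has no zeros. Therefore $a_0$ is a submersion, and the kernel of $\sigma$ is spanned by a holomorphic vector field $\xi$ with $\alpha(\xi)=1$.

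The flow of $\xi$ gives $X \simeq (S \times \bC)/\Lambda$, where $S$ is a K3 surface and the lattice $\Lambda$ acts on $S$ by automorphisms. Since $b_2(X)=23$, the action on $H^2(S,\bZ)$ is trivial. So the action on $S$ is trivial (\cite[Chapter 15]{Huy16}), and $X \simeq S \times \bC/\Lambda$. This is a K\"ahler manifold by \cite{Siu83}.
\end{proof}

\section{Non-K\"ahler limits in higher dimension}\label{s-example}

For completeness, we recall why Theorem~\ref{t-main} fails in every dimension $n \geq 4$. The example is not new. It combines the non-K\"ahler Mukai flops of \cite{Nam01, Yos01} with the deformations constructed in \cite{Huy97}.

\begin{example}
Let $E_1$ and $E_2$ be elliptic curves, and let $K$ be the generalised Kummer 4-fold of $E_1 \times E_2$. For $\tau \in E_2[3]$, the divisors in the linear system $|3 \cdot 0|$ on $E_1 \times \{\tau\}$ form a plane $\Pi_\tau \subset K$. These planes are disjoint. They are permuted by translations which act trivially on $H^2(K,\bQ)$, so their lines all have the same class.

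The plane $\Pi_0$ is Lagrangian, so its normal bundle is $\Omega^1_{\bP^2}$. Let $\mathcal{K} \to \Delta$ be a deformation of $K$ whose Kodaira--Spencer class corresponds to a K\"ahler class under $H^1(K,T_K) \simeq H^1(K,\Omega^1_K)$. The normal bundle of $\Pi_0$ in $\mathcal{K}$ is then the non-split extension of $\cO_{\bP^2}$ by $\Omega^1_{\bP^2}$, that is, $\cO_{\bP^2}(-1)^{\oplus 3}$. Flopping $\Pi_0$ gives a family $\mathcal{K}^+ \to \Delta$ with the same fibres over $t \neq 0$. Its central fibre $K^+$ is the Mukai flop of $K$ along $\Pi_0$.

On $K^+$, a line in the flopped plane and a line in $\Pi_\tau$, for $\tau \neq 0$, have opposite classes in $H_2(K^+,\bR)$. Hence $K^+$ is not K\"ahler, while the nearby fibres are Ricci-flat K\"ahler manifolds. Products with complex tori give examples in all dimensions $n \geq 4$.
\end{example}

\end{document}
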